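\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\def\A{\mathbb{A}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\cF{\mathcal{F}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\fP{\mathfrak{P}}
\def\eps{\varepsilon}

\begin{document}

\title{Effective Quantifier Elimination for Ordinary Differential Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cost of eliminating unknowns from ordinary algebraic differential equations. Let $\varphi$ be a formula obtained by quantifying existentially some of the unknowns in a Boolean combination of such equations with integer coefficients. Seidenberg proved in 1956 that $\varphi$ is equivalent, over differentially closed fields of characteristic $0$, to a quantifier-free formula. Grigoriev's algorithm of 1989 finds one in triple exponential time. We find one in single exponential time, with an optimal bound for its order. It follows that arbitrary formulas admit quantifier elimination in doubly exponential time, as they do over algebraically closed fields. We also show that the solvability of a system of ordinary differential equations and inequations can be decided in polynomial space. The same method gives single exponential bounds for the number and the degrees of the prime components of a system, and computes a prime decomposition in single exponential time.
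\end{abstract}

\section{Introduction}

In 1956, A. Seidenberg \cite{Seidenberg} proved the elimination theorem of differential algebra: {\it the values of the parameters for which a system of algebraic differential equations and inequations is solvable can be described by finitely many differential equations and inequations in the parameters alone.} In the language of model theory, differentially closed fields of characteristic $0$ admit quantifier elimination (see \cite{Marker}). Consistency, membership in a radical differential ideal and implicitization are all instances of this theorem. Another basic tool of the subject is J.F. Ritt's decomposition of a system into finitely many prime differential ideals \cite{Ritt}.

For algebraically closed fields, the cost of elimination has been understood since the 1980s. It is single exponential when the number of quantifier blocks is fixed, and doubly exponential in general \cite{Heintz,CG,FGM}. For ordinary differential fields, D. Grigoriev \cite{Grigoriev} gave in 1989 an algorithm whose running time is triple exponential in the number of unknowns to be eliminated. To our knowledge this general bound has not been improved, even for deciding whether a system has a solution (see the discussions in \cite{DJS-N,OPV}).

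Much better results hold under regularity assumptions. In their effective version of the differential L\"uroth theorem, L. D'Alfonso, G. Jeronimo and P. Solern\'o \cite{DJS-L} reduce the computation of a L\"uroth generator to an elimination problem in a polynomial ring with few variables. They use the fact that the graph of a differential rational map is given by a quasi-regular system of small differentiation index. This raises the question of whether every differential elimination problem reduces to algebraic problems in few variables.

\bigskip

We answer this question affirmatively. The \emph{size} of a formula is the largest of its bit length, the degrees of its polynomials and $2$. Our main result is the following (see Propositions \ref{equivalence} and \ref{cost}).

\begin{theorem}\label{main}
Let $\varphi(y)$ be a formula $\exists x_1\cdots\exists x_n\,\psi(x,y)$ of size $\lambda$, where $y=y_1,\dots,y_k$ and $\psi$ is a Boolean combination of ordinary differential polynomial equations with integer coefficients, of order at most $h_i$ in $x_i$ and at most $e$ in $y$. Put
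\[H:=h_1+\dots+h_n,\qquad N:=H+n,\qquad \nu:=N+k(e+1)+1.\]
Then a quantifier-free formula equivalent to $\varphi$ in all differentially closed fields of characteristic $0$ can be computed in time $\lambda^{\nu^{O(1)}}$. It has size $\lambda^{\nu^{O(1)}}$ and order at most $e+H$. If $k=0$, the truth of $\varphi$ can be decided in space $(\nu\log\lambda)^{O(1)}$.
\end{theorem}

Here and below, the algorithms are deterministic, time and space are counted in bits, and the implied constants are absolute. With orders of derivatives written in unary, the theorem places the existential theory of differentially closed fields, and so also membership in radical differential ideals, in PSPACE. Coefficients in $\Z[t]$ are covered by adding an unknown $t$ with $\dot t=1$. Iterating the theorem gives:

\begin{theorem}\label{general}
Let $\varphi$ be a prenex formula of size $\lambda$ and order at most $h$, with $r$ free or bound variables and $\omega\ge1$ blocks of quantifiers. An equivalent quantifier-free formula, of order at most $h(r+1)^\omega$, can be computed in time $\lambda^{((r+1)(h+1))^{O(\omega^2)}}$.
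\end{theorem}

Thus the cost is single exponential for fixed $\omega$ and doubly exponential in general. The degrees of the output can really grow at these rates, and the order $e+H$ cannot be lowered (Section \ref{sec:examples}). We prove no matching hardness result for the decision problem.

The method also applies to Ritt's decomposition. Let $X$ be the set of the $N$ variables $x_i^{(l)}$, $0\le l\le h_i$. To certain irreducible varieties $Z\subset\A^N$ one attaches a prime differential ideal $\fP(Z)$, the ideal of the general solution of the equations of $Z$ (see Section \ref{sec:prolongable}).

\begin{theorem}\label{decomposition}
Let $\cF$ be an ordinary differential field of characteristic $0$, and let $f=f_1,\dots,f_s\in\cF[X]$ have degrees at most $d$, with $d\ge2$. The radical differential ideal $\{f\}$ has at most $d^{(N+1)^{O(1)}}$ prime components. Each of them is of the form $\fP(Z)$ with
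\[\deg Z\le 3^{N(N-1)/2}\,d^N .\]
If the system $f=0$ has integer coefficients and size $\lambda$, then equations for varieties $Z_1,\dots,Z_\ell$, irreducible over $\Q$ and such that $\{f\}=\bigcap_i\fP(Z_i)$, can be computed in time $\lambda^{(N+1)^{O(1)}}$.
\end{theorem}

We do not claim that the computed decomposition is irredundant.

Like the arguments in \cite{HP,DJS-N,OPV}, our proof cuts down the variety of constraints, one dimension at a time, until the differential equations become compatible with it. Done directly, this requires the equations of a reduced variety at every step, and the degrees are squared each time. G. Binyamini \cite{Binyamini} avoided the squaring by viewing the variety as a limit of smooth complete intersections and differentiating these instead. We use this idea in a valuation-theoretic form. What we add is that the descent can be run inside one explicit finite family of quotients of Jacobian determinants, valid for all values of the parameters. The family is generated without computing radicals or components and without distinguishing cases. From it we extract a list of candidate equations for the last variety of the descent, and each candidate is tested by an algebraic formula in few variables.

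\bigskip

A different approach is to differentiate the system sufficiently often and then treat it as an algebraic one. Bounds for the number of differentiations are given in \cite{GKOS,DJS-N,OPV}. That number can be exponential \cite{GKOS}, so the resulting algebraic system may have exponentially many variables, and solving it by general methods takes doubly exponential time. Theorem \ref{main} therefore does not follow from a bound of this kind. The results of \cite{Binyamini} are single exponential bounds for the degree of the Zariski closure of the jets of the solutions of a given system. They do not provide an elimination algorithm, and that closure does not detect the singular components lying inside it. For decomposition algorithms used in practice, see \cite{BLOP}.

\bigskip

Section \ref{sec:prelim} fixes the notation and states the algorithmic results that we quote. Section \ref{sec:descent} contains the dimension descent. In Section \ref{sec:reduction} we turn it into a reduction to algebraically closed fields and prove Theorems \ref{main} and \ref{general}. Section \ref{sec:primes} is devoted to Theorem \ref{decomposition}, and Section \ref{sec:examples} to examples.

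\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions and notation}

All fields have characteristic $0$. A differential field $\cF$ has a single derivation $\delta$. We write $\cF\{y\}$ for the ring of differential polynomials in $y=y_1,\dots,y_k$, and $y^{[e]}$ for the set of the $y_i$ and their derivatives of order at most $e$. The radical differential ideal $\{f\}$ generated by a system $f$ is the intersection of finitely many minimal prime differential ideals, its \emph{prime components} \cite{Ritt}. A differential field $K$ is \emph{differentially closed} if every finite system of differential equations and inequations over $K$ that is solvable in an extension is solvable in $K$. Such a field is algebraically closed.

Fix unknowns $x=x_1,\dots,x_n$ and orders $h_1,\dots,h_n\ge0$, and let
\[X:=\{x_i^{(l)}:0\le l\le h_i\},\qquad X^-:=\{x_i^{(l)}:0\le l<h_i\}.\]
These sets have $N$ and $H$ elements respectively. If $\xi\in X^-$, its derivative $\dot\xi$ belongs to $X$. We regard $X$ as the set of coordinates of $\A^N$, and we order it so that $X^-$ is an initial segment. The \emph{jet} of a tuple $a=(a_1,\dots,a_n)$ in a differential field is the point $j(a)\in\A^N$ with coordinates $\delta^l(a_i)$.

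For $P\in\cF\{y\}[X]$ and $\xi\in X$ we put $\partial_\xi P:=\partial P/\partial\xi$. We denote by $\partial_0P$ the polynomial obtained by differentiating the coefficients of $P$, which lie in $\cF\{y\}$. If $P\in\cF\{y\}[X^-]$, its total derivative
\[\dot P=\partial_0P+\sum_{\xi\in X^-}\dot\xi\,\partial_\xi P\]
belongs to $\cF\{y\}[X]$.

\subsection{Prolongable varieties}\label{sec:prolongable}

Let $Z\subset\A^N$ be an irreducible variety over $\cF$, and let $Z^-\subset\A^H$ be the closure of its projection to the coordinates $X^-$. Let $T=T(Z)$ be the set of coordinates that are transcendental, in $\cF(Z)$, over the field generated by $\cF$ and the preceding coordinates. Then $T$ is a transcendence basis of $\cF(Z)$, and $T^-:=T\cap X^-$ is one of $\cF(Z^-)$.

A \emph{defining polynomial} for $\xi\in X\setminus T$ is a polynomial $q\in\cF[T,\xi]$ that vanishes on $Z$ while $\partial_\xi q$ does not. When $\xi\in X^-$ we also require that $q\in\cF[T^-,\xi]$. The functions
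\[p_{\xi,t}:=-\,\partial_tq/\partial_\xi q\ \in\cF(Z),\qquad t\in T\cup\{0\},\]
will be called the \emph{slopes} of $\xi$. They are the derivatives of the algebraic function $\xi$, so they do not depend on $q$. For $\xi\in X^-\setminus T$, the \emph{defect} of $\xi$ is
\[r_\xi:=\dot q/\partial_\xi q=\dot\xi-p_{\xi,0}-\sum_{t\in T^-}\dot t\,p_{\xi,t}\ \in\cF(Z).\]

We say that $Z$ is \emph{prolongable} if $\delta$ extends to a derivation $\cF(Z^-)\to\cF(Z)$ that sends every $\xi\in X^-$ to $\dot\xi$. This notion and the following criterion are classical (cf. \cite{Lando,PP}).

\begin{lemma}\label{criterion}
Let $U\subset X^-$ be a transcendence basis of $\cF(Z^-)$. For each $\xi\in X^-\setminus U$, let $q^\xi\in\cF[U,\xi]$ vanish on $Z$, with $\partial_\xi q^\xi$ not vanishing on $Z$. Then $Z$ is prolongable if and only if all the $\dot q^\xi$ vanish on $Z$. In particular, $Z$ is prolongable if and only if all its defects are zero.
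\end{lemma}

\begin{proof}
Exactly one derivation $\cF(Z^-)\to\cF(Z)$ extends $\delta$ and sends each $t\in U$ to $\dot t$. Applying it to $q^\xi=0$, we see that it sends $\xi$ to $\dot\xi-\dot q^\xi/\partial_\xi q^\xi$.
\end{proof}

Suppose that $Z$ is prolongable. Adjoin to $\cF(Z)$ new indeterminates $u^{(l)}$, for $u\in T\setminus X^-$ and $l\ge1$, and put $u^{(0)}:=u$. The derivation extends uniquely to the resulting field by $u^{(l)}\mapsto u^{(l+1)}$. In this differential field, the functions $x_1,\dots,x_n$ form a tuple $\eta_Z$ whose jet is the generic point of $Z$. We call $\eta_Z$ the \emph{generic solution} of $Z$, and we put
\[\fP(Z):=\{P\in\cF\{x\}:P(\eta_Z)=0\}.\]
This is a prime differential ideal, and $\fP(Z)\cap\cF[X]$ is the ideal of $Z$.

\subsection{Algorithms over algebraically closed fields}

We will use the following known results.

\begin{theorem}\label{known}
Consider prenex formulas in the language of fields, with integer coefficients, size at most $\lambda$, at most three blocks of quantifiers and at most $\rho$ free or bound variables, where $\rho\ge2$.
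\begin{enumerate}
\item[(a)] A quantifier-free formula, equivalent over algebraically closed fields of characteristic $0$ and of size $\lambda^{\rho^{O(1)}}$, can be computed in time $\lambda^{\rho^{O(1)}}$.
\item[(b)] The truth of a sentence can be decided in working space $(\rho\log\lambda)^{O(1)}$.
\item[(c)] Given a system of equations, equations for each of its irreducible components over $\Q$ can be computed in time $\lambda^{\rho^{O(1)}}$.
\end{enumerate}
\end{theorem}

Part (a) is proved in \cite{CG}, and part (c) in \cite{Chistov,Grigoriev-f}. Part (b) is the space form \cite{Borodin} of the parallel time bounds in \cite{FGM}. It also follows from the parallel bit complexity bound of \cite[Theorem 1.1]{Renegar} after separating real and imaginary parts.

\section{A dimension descent with parameters}\label{sec:descent}

Throughout this section, $f_1,\dots,f_s\in\cF[y^{[e]}][X]$ are polynomials of total degree at most $d$, with $d\ge2$.

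\subsection{Admissible sequences}

By a \emph{fraction} we mean a pair $(A,B)$ of elements of $\cF\{y\}[X]$ with $B\ne0$. We write it as $A/B$, but we never simplify it. Its degree, and its order in $y$, are the maxima of those of $A$ and $B$.

Let $g_i=A_i/B_i$, $1\le i\le c$, be fractions, with $1\le c\le N$, and let $T\subset X$ have $N-c$ elements. For $t\in X\cup\{0\}$ consider the column vector
\[w_t:=(B_i\,\partial_tA_i-A_i\,\partial_tB_i)_{1\le i\le c}.\]
Let $J$ be the determinant of the matrix with columns $w_\xi$, $\xi\in X\setminus T$. Let $J_{\xi,t}$ be the determinant obtained on replacing the column $w_\xi$ by $-w_t$. If $J\ne0$, the \emph{fractions derived from} $(g_1,\dots,g_c;T)$ are
\begin{align*}
S_{\xi,t}&:=J_{\xi,t}/J &&(\xi\in X\setminus T,\ t\in T\cup\{0\}),\\
R_\xi&:=\Big(\dot\xi J-J_{\xi,0}-\sum_{t\in T\cap X^-}\dot t\,J_{\xi,t}\Big)\Big/J &&(\xi\in X^-\setminus T).
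\end{align*}

\begin{definition}
A sequence of fractions $g_1,\dots,g_c$, with $0\le c\le N$, is \emph{admissible} if each $g_i$ is either one of the $f_l/1$, or is derived from $(g_1,\dots,g_{c'};T)$ for some $c'<i$ and some $T$.
\end{definition}

\begin{lemma}\label{sizes}
In an admissible sequence, $g_i$ has degree at most $3^{i-1}d$ and order at most $e+i-1$ in $y$. There are at most $(s+2^{O(N)})^N$ admissible sequences.
\end{lemma}

\begin{proof}
By induction, the determinants built from $g_1,\dots,g_{c'}$ have degree at most $2(d+3d+\dots+3^{c'-1}d)=(3^{c'}-1)d$. So the derived fractions have degree at most $3^{c'}d$. Their order exceeds that of $g_1,\dots,g_{c'}$ by at most one. Each term of the sequence is specified by an index $l$, or by $c'$, $T$, $\xi$ and possibly $t$, and this gives the count.
\end{proof}

\subsection{Adapted valuations}

Fix an algebraically closed differential field $K\supset\cF$ and a tuple $b\in K^k$. An admissible sequence is \emph{defined at $b$} if none of its denominators becomes the zero polynomial on substituting $y=b$. We then regard its terms as elements of $K(X)$. The substitution commutes with $\partial_0$ and with the $\partial_\xi$.

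\begin{definition}
Let $g_1,\dots,g_c$ be an admissible sequence defined at $b$. A valuation $v$ of $K(X)$, of any rank and trivial on $K$, is \emph{adapted} to the sequence if:
\begin{itemize}
\item $v\ge0$ on $K[X]$, and the \emph{center} of $v$, that is, the variety of the prime ideal $\{P\in K[X]:v(P)>0\}$, has dimension $N-c$;
\item the $g_i$ are nonzero in $K(X)$, and their values are linearly independent over $\Z$.
\end{itemize}
\end{definition}

The center may be a multiple component of the numerators of the $g_i$, or not a component at all. Then $J$ and all the $J_{\xi,t}$ may vanish on it. The next lemma says that their quotients still compute its slopes.

\begin{lemma}\label{residues}
Let $v$ be adapted to $g_1,\dots,g_c$, with center $Z$, and let $T=T(Z)$.
\begin{enumerate}
\item[(a)] The set $T\cup\{g_1,\dots,g_c\}$ is a transcendence basis of $K(X)$ over $K$, and the residue field of $v$ is finite over $K(Z)$.
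\item[(b)] If $c\ge1$, the determinant $J$ is nonzero in $K[X]$. For every defining polynomial $q$ of $\xi\in X\setminus T$ and every $t\in T\cup\{0\}$,
\begin{equation}\label{approx}
v\big(S_{\xi,t}+\partial_tq/\partial_\xi q\big)>0 .
\end{equation}
Hence the residues of $S_{\xi,t}$ and $R_\xi$ are $p_{\xi,t}$ and $r_\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The valuation is trivial on $K(T)$, and distinct monomials $g^\alpha$ have distinct values. So, for $\gamma_\alpha\in K(T)$ not all zero,
\[v\Big(\sum_\alpha\gamma_\alpha g^\alpha\Big)=\min_{\gamma_\alpha\ne0}v(g^\alpha).\]
The $N$ elements of $T\cup\{g_1,\dots,g_c\}$ are therefore algebraically independent, and the residue field of $E_0:=K(T,g_1,\dots,g_c)$ is $K(T)$. As $K(X)$ is finite over $E_0$, its residue field is finite over $K(T)$.

(b) By (a) and the Jacobian criterion, $J\ne0$. For $t\in T$, let $D_t$ be the $K$-derivation of $K(X)$ that sends $t$ to $1$ and kills the other elements of the basis in (a). Let $D_0$ be the extension of $\delta$ that kills the whole basis. The equations $D_tg_i=0$ read $\sum_{\xi\notin T}w_\xi D_t\xi=-w_t$. Thus $D_t\xi=S_{\xi,t}$ by Cramer's rule.

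We claim that $v(D_tG)\ge v(G)$ for all $G\in K(X)$. Let $\kappa$ be an algebraic closure of $K(T)$, and let $\Gamma$ be the ordered $\Q$-vector space spanned by the $v(g_i)$. The field of Hahn series $\kappa((\eps^\Gamma))$ is algebraically closed, and $g_i\mapsto\eps^{v(g_i)}$ embeds $E_0$ in it as a valued field. All extensions of a valuation to an algebraic closure are conjugate \cite[\S3.2]{EP}. So the embedding extends to an embedding of the valued field $(K(X),v)$.

Extend $D_t$ from $K(T)$ to $\kappa$, and then to Hahn series coefficient by coefficient. The derivation so obtained does not decrease valuations. It agrees with $D_t$ on $E_0$, and hence on the algebraic extension $K(X)$. This proves the claim.

Now $v(q)>0$, so $D_tq=\partial_tq+S_{\xi,t}\,\partial_\xi q$ has positive value. Since $v(\partial_\xi q)=0$, we obtain (\ref{approx}).
\end{proof}

\subsection{The chain rule at singular points}

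Let $Z\subset\A^N$ be an irreducible variety over $K$, with $T=T(Z)$, and let $\widetilde Z$ be its normalization in a finite extension of $K(Z)$. We regard the coordinates and the slopes as functions on $\widetilde Z$.

\begin{lemma}\label{chain}
Let $\xi\in X\setminus T$, and let $K'\supset K$ be an algebraically closed differential field. Let $z\in\widetilde Z(K')$ be a point at which all the slopes of $\xi$ are regular. Then
\[\delta(\xi(z))=p_{\xi,0}(z)+\sum_{t\in T}p_{\xi,t}(z)\,\delta(t(z)).\]
\end{lemma}

\begin{proof}
Let $q$ be a defining polynomial of $\xi$. There is an arc $z_\eps\in\widetilde Z(K'[[\eps]])$ with $z_0=z$ and $\partial_\xi q(z_\eps)\ne0$. Indeed, take a branch at $z$ of a curve that is not contained in $\partial_\xi q=0$, or the constant arc if $\dim Z=0$. Extend $\delta$ to $K'[[\eps]]$ coefficientwise. Differentiating $q(z_\eps)=0$ and dividing by $\partial_\xi q(z_\eps)$ gives the formula with $z_\eps$ in place of $z$. All the functions in it are regular at $z$, so we may set $\eps=0$.
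\end{proof}

\subsection{The descent}

\begin{proposition}\label{descent}
Let $a\in K^n$. There are an admissible sequence $g_1,\dots,g_c$ defined at $b$, and valuations $v_0,\dots,v_c$ adapted to its initial segments, whose centers $\A^N=Z_0\supset\dots\supset Z_c=:Z$ contain $j(a)$ and satisfy:
\begin{enumerate}
\item[(a)] each $f_l(b,X)$ vanishes on $Z$ if and only if it vanishes at $j(a)$;
\item[(b)] $Z$ is prolongable;
\item[(c)] if $Z^-\ne\A^H$ and $c_0$ is the first index with $Z_{c_0}^-=Z^-$, then $g_1,\dots,g_{c_0}$ have order at most $e+H-1$ in $y$.
\end{enumerate}
\end{proposition}

\begin{proof}
We start with the empty sequence and the trivial valuation $v_0$. Suppose that $g_1,\dots,g_c$ and $v_0,\dots,v_c$ have been constructed, each valuation ring being contained in the previous one. Let $L$ be the residue field of $v_c$, which is finite over $K(Z_c)$ by Lemma \ref{residues}. Let $\widetilde Z$ be the normalization of $Z_c$ in $L$, and choose a point $\tilde a\in\widetilde Z$ over $j(a)$.

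Let $c_0\le c$ be the first index with $Z_{c_0}^-=Z_c^-$. The varieties $Z_{c_0}$ and $Z_c$ have the same set $T^-$, and the same defining polynomials for the variables in $X^-\setminus T^-$. We call \emph{candidates} the fractions $f_l/1$, together with the fractions
\[S_{\xi,t},\quad R_\xi\qquad(\xi\in X^-\setminus T^-,\ t\in T^-\cup\{0\})\]
derived from $(g_1,\dots,g_{c_0};T(Z_{c_0}))$. An element of positive value for $v_{c_0}$ has positive value for $v_c$. So (\ref{approx}) remains true for $v_c$, and the residues of these fractions in $L$ are the slopes $p_{\xi,t}$ and the defects $r_\xi$ of $Z_c$.

\smallskip
\emph{The step.} Suppose that some candidate $G$ has a residue $\overline G\ne0$ that is not a unit of the local ring of $\widetilde Z$ at $\tilde a$. This ring is normal, so there is a prime divisor $W$ of $\widetilde Z$ through $\tilde a$ with $\mathrm{ord}_W\overline G\ne0$. In particular $c<N$. Put $g_{c+1}:=G$, and let $v_{c+1}$ be the composite of $v_c$ with $\mathrm{ord}_W$. Its valuation ring is the preimage of $\cO_{\widetilde Z,W}$ under the residue map of $v_c$.

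The center of $v_{c+1}$ is the image of $W$ under the finite map $\widetilde Z\to Z_c$. It contains $j(a)$ and has dimension $N-c-1$. The value group of $v_{c+1}$ maps onto that of $v_c$. The element $v_{c+1}(G)$ is nonzero and lies in the kernel, while the values of $g_1,\dots,g_c$ have independent images. So $v_{c+1}$ is adapted to $g_1,\dots,g_{c+1}$.

\smallskip
\emph{The end.} After at most $N$ steps, the residue of every candidate is either zero or a unit at $\tilde a$. Applied to the $f_l$, this gives (a). It also shows that the slopes of each $\xi\in X^-\setminus T^-$ are regular at $\tilde a$ (those with $t\in T\setminus X^-$ are zero). Since $\tilde a$ lies over a jet, $\delta(\zeta(\tilde a))=\dot\zeta(\tilde a)$ for all $\zeta\in X^-$. Lemma \ref{chain} then gives $r_\xi(\tilde a)=0$. Thus $r_\xi$ is not a unit at $\tilde a$, so it is zero. Lemma \ref{criterion} yields (b).

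\smallskip
\emph{The orders.} Put $\ell_c:=H-\dim Z_c^-$, a nondecreasing function of $c$. We show by induction that $g_{c+1}$ has order at most $e+\ell_c$. This is clear if $g_{c+1}$ is one of the $f_l$. Otherwise $\ell_c\ge1$, so $c_0\ge1$ and $\ell_{c_0-1}\le\ell_c-1$. By induction, $g_1,\dots,g_{c_0}$ have order at most $e+\ell_c-1$. The fractions derived from them have order at most $e+\ell_c$, as required. At the last index, the same bound for $g_1,\dots,g_{c_0}$ gives (c), because $\ell_c\le H$.
\end{proof}

\section{Reduction to algebraically closed fields and complexity bounds}\label{sec:reduction}

The variety $Z$ of Proposition \ref{descent} depends on $a$ and $b$. We now show that its defining polynomials can be taken from a finite list that depends on neither.

\subsection{A finite list of defining polynomials}

Let $g_1,\dots,g_c$ be an admissible sequence with $c\ge1$. Let $e'\ge0$ be its order in $y$, and put $Y:=y^{[e']}$. Let $T\subset X$ have $N-c$ elements, and let $\xi\in X\setminus T$. Put
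\[V:=N+k(e+N+1),\qquad \Delta:=3^Nd,\qquad D:=(V+1)\Delta^V.\]

\begin{lemma}\label{annihilator}
There is a nonzero polynomial $M\in\cF[Y,T,\xi,W_1,\dots,W_c]$ of degree at most $D$ such that $M(Y,T,\xi,g_1,\dots,g_c)=0$ in $\cF(Y,X)$.
\end{lemma}

\begin{proof}
We have $m+1$ rational functions in $m:=\#Y+N\le V$ variables. By Lemma \ref{sizes}, they can be written over the common denominator $B:=B_1\cdots B_c$ with all degrees at most $\Delta$. The map $M\mapsto B^DM(Y,T,\xi,g)$ is linear, and it sends polynomials of degree at most $D$ to polynomials of degree at most $D\Delta$. It has a nonzero kernel, because
\[\binom{D+m+1}{m+1}=\frac{D+m+1}{m+1}\binom{D+m}{m}>\Delta^m\binom{D+m}{m}\ge\binom{D\Delta+m}{m}.\]
\end{proof}

Choose one such $M$ for each admissible sequence, each $T$ and each $\xi$. Apply to $M$ an iterated partial derivative, of any order and in any of its variables. Then set to zero the variables $W_i$ and, if $\xi\in X^-$, also those of $T\setminus X^-$. Let $\cQ\subset\cF\{y\}[X]$ be the finite set of all polynomials obtained in this way.

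\begin{lemma}\label{list}
Let $v$ be adapted to an admissible sequence defined at $b$, of order $e'$ in $y$. Let $Z$ be its center and $T=T(Z)$. For every $\xi\in X\setminus T$ there is $q\in\cQ\cap\cF[y^{[e']}][T,\xi]$ such that $q(b,X)$ is a defining polynomial of $\xi$ on $Z$. If $\xi\in X^-$, then $q\in\cF[y^{[e']}][T^-,\xi]$.
\end{lemma}

\begin{proof}
Let $M$ be the polynomial chosen for these data. For a multi-index $\beta$, let $M_\beta\in K[T,\xi,W]$ be the result of substituting $y=b$ in $\partial^\beta M/\partial Y^\beta$. By Taylor's formula some $M_\beta$ is nonzero. Take one with $|\beta|$ minimal.

Apply $\partial^\beta/\partial Y^\beta$ to the identity $M(Y,T,\xi,g)=0$ and substitute $y=b$. This is allowed because the sequence is defined at $b$. Every term other than $M_\beta(T,\xi,g)$ contains as a factor a derivative in $W$ of some $M_{\beta'}$ with $|\beta'|<|\beta|$, so it vanishes. Hence $M_\beta(T,\xi,g)=0$ in $K(X)$.

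Write $M_\beta=\sum_\alpha m_\alpha(T,\xi)W^\alpha$. If every nonzero $m_\alpha$ had value $0$, the nonzero terms $m_\alpha g^\alpha$ would have distinct values, and their sum could not vanish. So some nonzero $m:=m_\alpha$ vanishes on $Z$.

Suppose that $\xi\in X^-$. The variables of $T\setminus X^-$ are algebraically independent over $K(Z^-)$, so all the coefficients of $m$ with respect to them vanish on $Z$. In this case we replace $m$ by a nonzero such coefficient.

No nonzero polynomial in $K[T]$ vanishes on $Z$. Hence there is $l\ge0$ such that $\partial_\xi^lm$ vanishes on $Z$ and $\partial_\xi^{l+1}m$ does not. Up to a nonzero rational factor, $\partial_\xi^lm$ is the specialization at $b$ of an element of $\cQ$ of the required form.
\end{proof}

Passing to the first derivative that survives a specialization is the device behind Canny's generalized characteristic polynomial \cite{Canny}.

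\subsection{An equivalent algebraic formula}

Let $\varphi(y)$ be the formula of Theorem \ref{main}. Take $\cF=\Q$, and let $f_1,\dots,f_s$ be the polynomials that occur in $\psi$. We regard $\psi$ as an algebraic formula in the variables $y^{[e]}$ and $X$.

A \emph{trial system} $\tau$ consists of a subset $U\subset X^-$ and, for each $\xi\in X^-\setminus U$, a polynomial
\[q^\xi\in\cQ\cap\Q[y^{[e+H-1]}][U,\xi].\]
The case $U=X^-$ is included. To $\tau$ we attach the formula
\[\Psi_\tau:=\ \psi\ \wedge\bigwedge_{\xi\in X^-\setminus U}\big(q^\xi=0\ \wedge\ \partial_\xi q^\xi\ne0\ \wedge\ \dot q^\xi=0\big),\]
in the algebraic variables $y^{[e+H]}$ and $X$. Let $\Theta_\tau(y^{[e+H]})$ be the statement:
\begin{center}
\emph{the projection of the set $\{X:\Psi_\tau\}$ to the coordinates $U$ is Zariski dense.}
\end{center}

\begin{proposition}\label{equivalence}
In every differentially closed field $K$, the formula $\varphi$ is equivalent to the disjunction of the $\Theta_\tau$ over all trial systems $\tau$.
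\end{proposition}

\begin{proof}
Fix $b\in K^k$. By quantifier elimination for algebraically closed fields, $\Theta_\tau$ holds at $b$ if and only if $\Psi_\tau$ is satisfied, over some field extension of $K$, by a point whose coordinates $U$ are algebraically independent over $K$.

Suppose that there is such a point, and let $Z$ be the irreducible variety over $K$ of which it is a generic point. The conditions $q^\xi=0$ and $\partial_\xi q^\xi\ne0$ show that $U$ is a transcendence basis of $K(Z^-)$. By Lemma \ref{criterion}, $Z$ is prolongable. The jet of $\eta_Z$ is the generic point of $Z$, so $\psi(\eta_Z,b)$ holds. As $K$ is differentially closed, $\varphi(b)$ holds in $K$.

Conversely, suppose that $\psi(a,b)$ holds for some $a\in K^n$, and apply Proposition \ref{descent}. By part (a), the generic point of $Z$ satisfies $\psi$. Let $U:=T(Z)\cap X^-$. If $U\ne X^-$, apply Lemma \ref{list} to the valuation $v_{c_0}$. By part (c), it provides polynomials $q^\xi$ that form a trial system $\tau$. They specialize to defining polynomials on $Z_{c_0}$, and hence on $Z$, because $Z_{c_0}^-=Z^-$. By part (b) and Lemma \ref{criterion}, the $\dot q^\xi$ vanish on $Z$. So the generic point of $Z$ satisfies $\Psi_\tau$, and $\Theta_\tau$ holds at $b$.
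\end{proof}

Density can be expressed with few quantifiers, by a standard argument. A constructible set $C\subset K^m$ is dense if and only if $m+1$ of its translates cover $K^m$. Indeed, finitely many sets that are not dense cannot cover $K^m$. If $C$ is dense, its complement lies in a proper closed set, and $m+1$ translates of that closed set can be chosen successively so that the dimension of their intersection drops at each step. Thus, with $m=\#U$, the statement $\Theta_\tau$ is equivalent to
\begin{equation}\label{threeblocks}
\exists\,z_0,\dots,z_m\in K^m\ \ \forall\,z\in K^m\ \ \exists\,X\quad\Big(\Psi_\tau\wedge\bigvee_{i=0}^mU=z+z_i\Big).
\end{equation}
This formula belongs to the language of fields. It has three blocks of quantifiers and $\nu^{O(1)}$ variables.

\subsection{Complexity bounds}

\begin{proposition}\label{cost}
The formulas (\ref{threeblocks}), for all trial systems, have size $\lambda^{\nu^{O(1)}}$ and can be computed in time $\lambda^{\nu^{O(1)}}$. They can also be produced in working space $(\nu\log\lambda)^{O(1)}$.
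\end{proposition}

\begin{proof}
Call a quantity \emph{small} if it is at most $\lambda^{\nu^{O(1)}}$. We may take $s,d\le\lambda$, and we have $V\le\nu^2$. So $\Delta$ and $D$ are small, and so is the number of monomials of degree at most $D\Delta$ in $V+1$ variables.

By Lemma \ref{sizes}, the number of admissible sequences is small. Each sequence is computed in at most $N$ rounds of partial derivatives, products and determinants of size at most $N$. A round changes a bound $\sigma$ for the bit length of the coefficients into $2N\sigma+(\nu\log\lambda)^{O(1)}$. So all bit lengths remain small.

Each polynomial $M$ is a nonzero vector in the kernel of an integer matrix whose dimensions and bit lengths are small, and we take it with integer coefficients. It has a small number of nonzero partial derivatives. Therefore $\#\cQ$ is small, and so is the number of trial systems, which is at most $(1+\#\cQ)^H$. This proves the bounds for size and time.

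Sums, iterated products and determinants of polynomials of this size reduce to the same operations on integers by Kronecker substitution. These operations, and the computation of a kernel vector, take polylogarithmic parallel time \cite{BGH,Mulmuley}. Hence they take working space polylogarithmic in a small quantity \cite{Borodin}, that is, $(\nu\log\lambda)^{O(1)}$. Each formula (\ref{threeblocks}) results from composing $O(N)$ stages of this kind. If the bits of the intermediate results are recomputed whenever they are needed, the working spaces of the stages add up. Finally, a trial system is specified by $(\nu\log\lambda)^{O(1)}$ bits, so the trial systems can be enumerated in the same space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{known}(a) to each formula (\ref{threeblocks}) and take the disjunction of the results. By Proposition \ref{equivalence}, this disjunction is equivalent to $\varphi$. It involves only the variables $y^{[e+H]}$. The bounds for time and size follow from Proposition \ref{cost}. If $k=0$, we run through the trial systems and apply Theorem \ref{known}(b) to each, recomputing its input on demand.
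\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Eliminate the blocks starting from the innermost one, and treat universal blocks by negation. By Theorem \ref{main}, each elimination multiplies the bound for the order by at most $r+1$. Hence at every stage the parameter $\nu$ is at most $((r+1)(h+1))^\omega$. Each elimination therefore raises the size to a power $((r+1)(h+1))^{O(\omega)}$, and its running time obeys the same bound. There are $\omega$ eliminations.
\end{proof}

\section{Prime decomposition}\label{sec:primes}

In this section there are no parameters, so $k=0$. The variety $Z$ of Proposition \ref{descent} contains the jet of $a$, but $a$ may be a singular solution, that is, not a zero of $\fP(Z)$. We show that this cannot happen when all the slopes are regular.

\subsection{A specialization criterion}

\begin{lemma}\label{specialization}
Let $Z$ be a prolongable irreducible variety over an algebraically closed differential field $K$. Let $\widetilde Z$ be its normalization in a finite extension of $K(Z)$. Let $a\in K^n$, and let $\tilde a\in\widetilde Z$ lie over $j(a)$. If the slopes of all the variables $\xi\in X\setminus T(Z)$ are regular at $\tilde a$, then $a$ is a zero of $\fP(Z)$.
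\end{lemma}

\begin{proof}
Put $T=T(Z)$. We first show that $\tilde a$ is isolated in its fiber under the map $\widetilde Z\to\A^{\#T}$ given by the coordinates $T$. Otherwise the fiber contains an irreducible curve through $\tilde a$. Let $z$ be its generic point. Since $\widetilde Z\to Z$ is finite, some $\xi(z)$ is transcendental over $K$. So $\delta$ can be extended to the algebraic closure of $K(z)$ with an arbitrary value at $\xi(z)$. But the slopes are regular at $z$, and $t(z)\in K$ for $t\in T$. Lemma \ref{chain} then determines $\delta(\xi(z))$, a contradiction.

Take indeterminates $\sigma_t$ for $t\in T$, and $\sigma_u^{(l)}$ for $u\in T\setminus X^-$ and $l\ge1$, with $\sigma_u^{(0)}:=\sigma_u$. Let $\kappa$ be the algebraic closure of the field they generate over $K$. In $\widetilde Z_\kappa\times\A^1$, which has dimension $\#T+1$, consider the $\#T$ equations
\[t=t(\tilde a)+\eps\sigma_t\qquad(t\in T),\]
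where $\eps$ is the coordinate of $\A^1$. Their solution set contains a curve through $(\tilde a,0)$. By the previous paragraph, $\eps$ is not constant on it. A branch of this curve gives a solution $z\in\widetilde Z(\cO)$ that reduces to $\tilde a$, where $\cO=\kappa[[\eps^{1/m}]]$ for some $m$. The $t(z)$ are algebraically independent over $K$, so $z$ is a generic point of $\widetilde Z$ over $K$.

For $\xi\notin T$, implicit differentiation gives $d\xi(z)/d\eps=\sum_{t\in T}p_{\xi,t}(z)\sigma_t\in\cO$. So the series $\xi(z)$ has no term whose exponent lies strictly between $0$ and $1$. Therefore
\begin{equation}\label{lipschitz}
\xi(z)-\xi(\tilde a)\in\eps\cO\qquad\text{for all }\xi\in X.
\end{equation}

Extend $\delta$ to $\kappa$ by $\delta\sigma_t=0$ for $t\in T^-$ and $\delta\sigma_u^{(l)}=\sigma_u^{(l+1)}$ for $u\in T\setminus X^-$. Let $\delta$ and the $\partial/\partial\sigma_t$ act on series coefficientwise, and put
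\[\mathcal D:=\delta+\sum_{t\in T^-}\frac{\dot t(z)-\dot t(\tilde a)}{\eps}\,\frac{\partial}{\partial\sigma_t}.\]
By (\ref{lipschitz}), $\mathcal D$ is a derivation of $\cO$ that preserves $\eps\cO$. For $t\in T^-$ we have $\delta(t(\tilde a))=\dot t(\tilde a)$, and so $\mathcal D(t(z))=\dot t(z)$. Since the defects of $Z$ vanish, $\mathcal D(\xi(z))=\dot\xi(z)$ for all $\xi\in X^-$. For $u\in T\setminus X^-$ and $l\ge1$, the elements
\[\mathcal D^l(u(z))=\delta^l(u(\tilde a))+\eps\sigma_u^{(l)}\]
are algebraically independent over $K(z)$.

It follows that $\eta:=(x_1(z),\dots,x_n(z))$ is a copy of the generic solution $\eta_Z$ in $(\cO,\mathcal D)$. By (\ref{lipschitz}), $\eta\equiv a$ modulo the differential ideal $\eps\cO$. So every differential polynomial over $K$ that vanishes at $\eta$ vanishes at $a$.
\end{proof}

\subsection{Bounds for the components}

\begin{proof}[Proof of Theorem \ref{decomposition}]
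Let $\fP$ be a prime component of $\{f\}$. Let $a$ be a generic zero of $\fP$ in an algebraically closed differential field $K\supset\cF$.

Run the descent of Proposition \ref{descent} with more candidates: at step $c$, allow also all the fractions $S_{\xi,t}$ derived from $(g_1,\dots,g_c;T(Z_c))$. By Lemma \ref{residues}, their residues are all the slopes of $Z_c$. The step and the proofs of (a) and (b) are unchanged. We end with a valuation $v$, adapted to an admissible sequence $g_1,\dots,g_c$, whose center $Z$ is prolongable and lies in $f=0$. Now all the slopes are regular at $\tilde a$. By Lemma \ref{specialization}, $a$ is a zero of $\fP(Z)$.

By Lemma \ref{list}, the variables $\xi\notin T:=T(Z)$ have defining polynomials $q^\xi\in\cQ\subset\cF[X]$. Let $Z'$ be the irreducible variety over $\cF$ whose ideal is the contraction of that of $Z$. It has the same dimension as $Z$, so $\cF(Z')$ and $K$ are algebraically disjoint over $\cF$. Hence $T(Z')=T$, the $q^\xi$ are defining polynomials on $Z'$, and $Z'$ is prolongable by Lemma \ref{criterion}. The construction of the generic solutions gives $\fP(Z')=\fP(Z)\cap\cF\{x\}$. Therefore $\{f\}\subset\fP(Z')\subset\fP$, and the minimality of $\fP$ implies that $\fP=\fP(Z')$.

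\smallskip
\emph{Degree.} Let $T'$ consist of $N-c$ general linear forms over $\cF$, so that $\deg Z'=[\cF(Z'):\cF(T')]$. As in Lemma \ref{residues}(a), the field $\cF(X)$ is finite over $\cF(T',g)$, and the residue field of the latter is $\cF(T')$. The residue field of $\cF(X)$ contains $\cF(Z')$, and the residue degree of a finite extension is at most its degree. So
\[\deg Z'\le[\cF(X):\cF(T',g)]\le\prod_{i=1}^c3^{i-1}d\le3^{N(N-1)/2}d^N.\]
The middle inequality is B\'ezout's inequality \cite{Heintz}: the points of a generic fiber of $(T',g)$ are isolated solutions of linear equations together with equations $A_i-\gamma_iB_i=0$.

\smallskip
\emph{Number.} Replacing $f$ by a basis of its linear span, we may assume that $s\le(d+1)^N$. Then $D$ and $\#\cQ$ are at most $d^{(N+1)^{O(1)}}$. By the Jacobian criterion, $Z'$ is an irreducible component of the variety defined by the $q^\xi$, $\xi\notin T$. There are at most $(1+\#\cQ)^N$ such systems, and each has at most $D^N$ components.

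\smallskip
\emph{Algorithm.} Let $\cF=\Q$. Run through all $T\subset X$ and all families $(q^\xi)_{\xi\notin T}$ in $\cQ$ with $q^\xi\in\Q[T,\xi]$, and with $q^\xi\in\Q[T\cap X^-,\xi]$ when $\xi\in X^-$. Compute the irreducible components of each system by Theorem \ref{known}(c). Keep the components on which no $\partial_\xi q^\xi$ vanishes identically, while all the $f_l$ and all the $\dot q^\xi$ with $\xi\in X^-\setminus T$ do. These conditions are tested by Theorem \ref{known}(a).

On a retained component, $T$ is a transcendence basis by the Jacobian criterion, and $T\cap X^-$ is one for the projection to $\A^H$. So the component is prolongable by Lemma \ref{criterion}, and the ideal attached to it contains $f$. By the first part of the proof, every prime component of $\{f\}$ is obtained. The time bound follows as in Proposition \ref{cost}.
\end{proof}

\section{Examples}\label{sec:examples}

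The first two examples illustrate the constructions, and the last two give lower bounds.

\bigskip

\noindent\textbf{Example 1.} Let $\varphi$ be $\exists x\,(x^2=y_1\wedge\dot x=y_2)$. Then $X=\{x,\dot x\}$, $H=1$ and $e=0$. For $g_1=x^2-y_1$ and $T=\{\dot x\}$ we find
\[J=2x,\qquad S_{x,0}=\frac{\dot y_1}{2x},\qquad R_x=\frac{2x\dot x-\dot y_1}{2x}.\]
When $y_1$ is specialized to $0$, the equation $g_1=0$ is not reduced, and $J$ vanishes on the center $x=0$. The fraction $S_{x,0}$ specializes to $0$, which is still the correct slope.

We may take $M=x^2-y_1-W_1$, so that $\cQ$ contains $x^2-y_1$ and $2x$. The two corresponding trial systems, with $U=\emptyset$, give
\[\big(y_1\ne0\ \wedge\ \dot y_1^{\,2}=4y_1y_2^2\big)\ \vee\ \big(y_1=0\ \wedge\ y_2=0\big).\]
This formula is equivalent to $\varphi$: its two parts correspond to the cases $x\ne0$ and $x=0$.

\bigskip

\noindent\textbf{Example 2.} Let $f=\dot x^2-4x$ and $a=0$. The first step of the descent gives the parabola $Z_1=\{f=0\}$. It is prolongable, so the descent of Proposition \ref{descent} stops there. However, $\fP(Z_1)$ contains $\ddot x-2$, which does not vanish at $a$. Accordingly, the slope $p_{\dot x,x}=2/\dot x$ has a pole at $j(a)$. The descent of Section \ref{sec:primes} takes one more step and reaches $Z_2=\{(0,0)\}$. We recover the classical decomposition $\{f\}=\fP(Z_1)\cap\fP(Z_2)$.

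\bigskip

\noindent\textbf{Example 3.} The order in Theorem \ref{main} is optimal. The formula
\[\exists x_1\cdots\exists x_n\ \big(x_1=y_1^{(e)}\wedge x_2=x_1^{(h_1)}\wedge\dots\wedge x_n=x_{n-1}^{(h_{n-1})}\wedge y_2=x_n^{(h_n)}\big)\]
is equivalent to $y_2=y_1^{(e+H)}$. For a generic solution of this equation, the derivatives of $y_1$ and $y_2$ of order less than $e+H$ are algebraically independent. No quantifier-free formula of order less than $e+H$ can distinguish such a solution from a differentially independent pair.

\bigskip

\noindent\textbf{Example 4.} The algebraic lower bounds for the degrees remain valid when derivatives are allowed in the output. Suppose that a quantifier-free differential formula defines the curve $y_2=y_1^m$. Setting all derivatives to zero, we obtain an algebraic formula that defines this curve over the algebraically closed field of constants. One of its polynomials must be nonzero and vanish on the curve, so it has degree at least $m$.

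With one block, the equations $x_1=y_1$, $x_{i+1}=x_i^d$ and $y_2=x_n^d$ give $m=d^n$. With alternating quantifiers we use the formulas of \cite{Heintz}. Let $\varphi_0(y_1,y_2)$ be $y_2=y_1^2$, and let $\varphi_{l+1}(y_1,y_2)$ be
\[\exists z\,\forall u\,\forall w\ \Big(\big((u=y_1\wedge w=z)\vee(u=z\wedge w=y_2)\big)\rightarrow\varphi_l(u,w)\Big).\]
Then $\varphi_l$ has $O(l)$ symbols and gives $m=2^{2^l}$. So the single exponential growth in Theorem \ref{main} and the doubly exponential growth in Theorem \ref{general} are both unavoidable for the size of the output.

\end{document}
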